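# The subgradient method on definable functions: sharp slowdown, sharp oscillation compensation, and convergence for steps $k^{-a}$ with $a>1/2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bolte, Pauwels and Ríos-Zertuche proved that bounded subgradient sequences slow down and that their oscillations compensate locally. For locally Lipschitz functions definable in any o-minimal structure, we prove both statements with optimal exponents. We also prove that bounded sequences converge to a single critical point when the steps are $O(k^{-a})$ with $a>1/2$, and that this holds almost surely for the stochastic method. A semialgebraic example shows that convergence can fail for every $a\le 1/2$. The main tool is an energy inequality whose error is almost linear in the step size and independent of the number of steps.

## 1. Introduction

Let $f:\mathbb R^n\to\mathbb R$ be locally Lipschitz, with Clarke subdifferential $\partial^cf$. The subgradient method is
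$$x_{k+1}=x_k-\varepsilon_kv_k,\qquad v_k\in\partial^cf(x_k),\qquad k\ge1.$$
Throughout, $\varepsilon_k>0$, $\varepsilon_k\to0$ and $\sum_k\varepsilon_k=\infty$.

### 1.1 Known results

For definable $f$, Davis, Drusvyatskiy, Kakade and Lee [6] proved that the limit points of a bounded sequence are critical and that its values converge. Bolte, Pauwels and Ríos-Zertuche [3] described the dynamics for path differentiable $f$. Under a weak Sard condition, which definable functions satisfy, their main theorems give the following.

* *Lengthy separations.* The time $\sum\varepsilon_k$ needed to travel between separated neighborhoods of two limit points tends to infinity.
* *Oscillation compensation.* For continuous cutoffs $\chi$, one has $\sum_{k<K}\varepsilon_k\chi(x_k)v_k=o(\sum_{k<K}\varepsilon_k)$.
* *Criticality.* Every limit point is critical.

Stochastic extensions are in [1, 15]. These results give neither rates nor convergence of $(x_k)$. Convergence is false in that generality: Ríos-Zertuche [14] constructed a nonconvergent bounded sequence, with steps of order $1/k$, for a Whitney stratifiable function satisfying the Kurdyka–Łojasiewicz inequality.

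The strongest convergence theorem we know is due to Lai and Song [12]. For $f$ definable in a *polynomially bounded* o-minimal structure, they prove convergence for decreasing steps of order $1/k$. Their diameter estimate also covers steps $k^{-a}$ when $a$ is close enough to $1$, depending on $f$. Chzhen and Schechtman [5] gave another proof for steps $1/k$. They also obtained stationarity rates, with exponents depending on a stratification of $f$.

For the mini-batch method, Kong [10] disproved a convergence conjecture of Bolte and Pauwels [2, Remark 12]. His example has $\sum\varepsilon_k^2=\infty$, and he leaves the square-summable case open.

### 1.2 New results

Fix any o-minimal expansion of the real field. **From now on $f$ is locally Lipschitz and definable.** Let $D$ be a definable convex-valued conservative field for $f$ [2]. This means that $D:\mathbb R^n\rightrightarrows\mathbb R^n$ is locally bounded, has a closed definable graph and nonempty convex values, and satisfies
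$$(f\circ\gamma)'(t)=v\cdot\gamma'(t)\quad\text{for a.e. }t\text{ and all }v\in D(\gamma(t))\tag{1}$$
along every absolutely continuous curve $\gamma$. The main example is $D=\partial^cf$ [2, 6].

**Theorem 1.** Let $x_{k+1}=x_k-\varepsilon_kv_k$ with $v_k\in D(x_k)$, and suppose that $(x_k)$ is bounded. Let $\chi:\mathbb R^n\to\mathbb R$ be Lipschitz.

1. *(Lengthy separations.)* For all $r>0$ and $\delta\in(0,1)$ there is $k_0$ such that, whenever $k_0\le i<j$ and $|x_i-x_j|\ge r$,
$$\sum_{i\le k<j}\varepsilon_k\ \ge\ \Big(\max_{i\le k<j}\varepsilon_k\Big)^{-1+\delta}.$$
2. *(Oscillation compensation.)* If $\varepsilon_k=O(k^{-a})$ with $0<a\le1/2$, then for every $\delta>0$,
$$\sum_{k<K}\varepsilon_k\chi(x_k)v_k=O(K^{1-2a+\delta}).$$
3. *(Convergence.)* If $\varepsilon_k=O(k^{-a})$ with $1/2<a\le1$, then the series $\sum_k\varepsilon_k\chi(x_k)v_k$ converges, and $x_k$ converges to a point $\bar x$ with $0\in D(\bar x)$.

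The exponents do not depend on $f$, on $n$ or on the structure. The steps need not be monotone.

**Theorem 2.** Let $x_{k+1}=x_k-\varepsilon_k(v_k+\zeta_k)$, with deterministic steps and $v_k\in D(x_k)$. Suppose that $x_k$ and $v_k$ are adapted to a filtration $(\mathcal F_k)$. Suppose that, for every $R$, the variables $\zeta_k1_{\{|x_k|\le R\}}$ have conditional mean zero given $\mathcal F_k$ and form a bounded sequence in $L^m$ for every $m<\infty$. Then parts 2 and 3 of Theorem 1 hold almost surely on the event that $(x_k)$ is bounded.

This covers the mini-batch method of [2], whose noise is locally bounded. The convergence conjectured there therefore holds for steps $O(k^{-a})$ with $a>1/2$.

**Theorem 3 (Sharpness).** There are a locally Lipschitz semialgebraic $f:\mathbb R^6\to\mathbb R$ and a linear function $\chi$ with the following property. For all nonincreasing steps with $\sum\varepsilon_k^2=\infty$, some bounded Clarke subgradient sequence fails to converge and satisfies
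$$\Big|\sum_{k<K}\varepsilon_k\chi(x_k)v_k\Big|\ge c\sum_{k<K}\varepsilon_k^2$$
for some $c>0$ and all large $K$. If $\varepsilon_k=k^{-a}$ with $0<a\le1/2$, there are also arbitrarily large $i<j$ with $|x_i-x_j|\ge1$ and $\sum_{i\le k<j}\varepsilon_k\le C/\varepsilon_i$.

Thus all three exponents in Theorem 1 are optimal. In particular, *the steps $k^{-a}$, $0<a\le1$, make every bounded subgradient sequence of every definable locally Lipschitz function converge if and only if $a>1/2$.*

Nonincreasing steps in $\ell^p$ are $O(k^{-1/p})$. So the only nonincreasing steps for which we leave convergence undecided are those that lie in $\ell^2$ but in no $\ell^p$ with $p<2$.

### 1.3 The energy inequality

Fix a closed ball $B$. Following Goldstein [9], put
$$D_\varepsilon(x)=\operatorname{conv}\bigcup_{|y-x|\le\varepsilon}D(y).$$

For $0<\varepsilon<1$, an **$\varepsilon$-curve** is a $(1/\varepsilon)$-Lipschitz map $x:I\to B$ on a compact interval, together with a measurable $v(t)\in D_\varepsilon(x(t))$, such that
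$$\Big|x(t)-x(s)+\int_s^tv\Big|^2\le\varepsilon(t-s)\qquad(s<t).\tag{2}$$
Restrictions of $\varepsilon$-curves are $\varepsilon$-curves. For an interpolated subgradient sequence the left side of (2) vanishes. The right side leaves room for noise.

**Theorem 4.** For every $\delta\in(0,1)$ there is $\varepsilon_*>0$ such that every $\varepsilon$-curve with $\varepsilon<\varepsilon_*$ satisfies
$$f(x(t))+(1-\delta)\frac{|x(t)-x(s)|^2}{t-s}\le f(x(s))+\varepsilon^{1-\delta}\qquad(s<t).$$

The proof has three steps. In Section 3 we color $B$ with few colors, so that any two points of the same color are related by an approximate infinitesimal symmetry of $f$. In Section 4 we integrate these symmetries along the curve to bound its displacement. In Section 5 we count colors to show that $f$ cannot increase much. Sections 6–8 then prove Theorems 1–3.

Lipschitz vector fields adapted to a singular set come from the Lipschitz stratifications of Mostowski and Parusiński (see [13]), which Lai and Song brought to this subject. Such stratifications need not exist without polynomial boundedness. We construct our fields from a selection theorem of Fefferman and Shvartsman instead. The idea of testing an inequality along a definable curve of worst cases is taken from Kurdyka [11].

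## 2. Conventions and tools

Let $B'$ be the closed $1$-neighborhood of $B$, and let
$$\Gamma=\{(y,v):y\in B',\ v\in D(y)\}.$$
Choose $L\ge1$ bounding both $|v|$ on $\Gamma$ and the Lipschitz constant of $f$ on $B'$.

Constants $C$, and the meaning of "$\varepsilon$ small", may depend on $f,D,B$ and on fixed exponents. They never depend on the curve or on its duration. For an $\varepsilon$-curve and a time interval $J$, write
$$F=f\circ x,\qquad h(J)=\varepsilon+\operatorname{osc}_JF.$$

We use the following standard facts about o-minimal structures [7].

* **Definable choice.** A definable family of nonempty sets has a definable selection.
* **Uniform monotonicity.** Consider a definable family of real functions on intervals. After removing a uniformly bounded number of points, each member is $C^1$ and monotone on each remaining interval.
* **Uniform connectedness.** The members of a definable family of sets have a uniformly bounded number of connected components. There is one definable family of continuous paths such that any two points of any such component are joined inside it by a path of the family.

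The last fact follows from definable triviality and triangulation. These identify the members, definably in the parameter, with finitely many finite unions of open simplices. There one uses polygonal paths with boundedly many segments.

We also use the following theorem.

**Finiteness principle** (Fefferman–Shvartsman [8, Theorem 1.1]). *Assign a nonempty compact convex subset of $\mathbb R^n$ to each point of a metric space, and let $\Lambda>0$. If the assignment has a $\Lambda$-Lipschitz selection on every set of at most $2^n$ points, then it has a $C_n\Lambda$-Lipschitz selection on the whole space. The constant $C_n$ depends only on $n$.*

Finally, we use a dyadic form of Young's estimate [16]. Let $Y,Z:[s,s+T]\to\mathbb R^n$ be Lipschitz, with moduli of continuity $\omega_Y,\omega_Z$. Then
$$\Big|\int_s^{s+T}(Y-Y(s))\cdot dZ\Big|\le\sum_{k\ge1}2^{k-1}\omega_Y(2^{-k}T)\,\omega_Z(2^{-k}T).\tag{3}$$
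Indeed, the $k$th term bounds the difference between the left Riemann sums with $2^k$ and $2^{k-1}$ equal intervals.

## 3. Approximate symmetries

Let $p\in B$, $0<r<1$ and $\rho,h\ge r$. Let $\tau=((y_i,v_i))_{i\le2^n}$ be a tuple of points of $\Gamma$. For $(\xi,\lambda)\in\mathbb R^n\times\mathbb R$, define $\nu^\tau_{p,r,\rho,h}(\xi,\lambda)$ as the least $\Lambda\ge0$ for which there are vectors $\xi_i\in\mathbb R^n$ with
$$\begin{aligned}|\xi_i-\xi_j|&\le\Lambda(|y_i-y_j|+r),\\ |\xi_i-\xi|&\le\Lambda(|y_i-p|+\rho),\\ |v_i\cdot\xi_i-\lambda|&\le\Lambda(|f(y_i)-f(p)|+h)\end{aligned}\tag{4}$$
for all $i,j$. This is a seminorm in $(\xi,\lambda)$. Taking $\xi_i=0$ shows that it is at most $(|\xi|+|\lambda|)/r$. Hence
$$\nu_{p,r,\rho,h}=\sup_\tau\nu^\tau_{p,r,\rho,h}$$
is a finite seminorm, definable in all its arguments. When $\rho=h=r$ we write $\nu_{p,r}$ and $\nu_{p,r}^\tau$.

**Lemma 5.** Suppose that $\nu_{p,r,\rho,h}(\xi,\lambda)\le\Lambda$, where $\Lambda>0$. Then there is $X:\mathbb R^n\to\mathbb R^n$ with $\operatorname{Lip}X\le C\Lambda$, $|X(p)-\xi|\le C\Lambda\rho$, and
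$$|v\cdot X(x)-\lambda|\le C\Lambda\big(|f(x)-f(p)|+h+\varepsilon\big)$$
for all $x\in B$, $\varepsilon\in(0,1)$ and $v\in D_\varepsilon(x)$.

*Proof.* Give $\Gamma$ the metric in which distinct points $(y,v)$ and $(y',v')$ have distance $|y-y'|+r$. Assign to $(y,v)$ the compact convex set
$$\big\{w:\ |w-\xi|\le\Lambda(|y-p|+\rho),\ \ |v\cdot w-\lambda|\le\Lambda(|f(y)-f(p)|+h)\big\}.$$
By (4), these sets are nonempty and the finiteness principle applies. Let $\tilde X$ be a $C_n\Lambda$-Lipschitz selection. Define the coordinates of $X$ by McShane's formula,
$$X^l(z)=\inf_{(y,v)\in\Gamma}\big(\tilde X^l(y,v)+C_n\Lambda|z-y|\big).$$
Then $\operatorname{Lip}X\le C\Lambda$, and $|X(y)-\tilde X(y,v)|\le C\Lambda r$ on $\Gamma$. Taking $y=p$ gives the bound at $p$.

If $|y-x|\le\varepsilon$ and $v\in D(y)$, then
$$|v\cdot X(x)-\lambda|\le CL\Lambda(\varepsilon+r)+\Lambda\big(|f(x)-f(p)|+L\varepsilon+h\big).$$
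This bound passes to convex combinations of such $v$. ∎

**Lemma 6.** There are bounded definable functions $g_1,\dots,g_M$ on $B\times(0,1)$ with the following property. Let $s\mapsto(p(s),r(s))\in B\times(0,1)$ be definable on an interval, and put $G_l(s)=g_l(p(s),r(s))$. Then, for almost every $s$,
$$\nu_{p(s),r(s)}\big(p'(s),(f\circ p)'(s)\big)\le4\sum_{l=1}^M\frac{|G_l'(s)|}{|G_l(s)|+r(s)}.\tag{5}$$

*Proof.* Fix $(p,r)$ and pass to the quotient by the kernel of $\nu_{p,r}$. The unit sphere has a $1/4$-net $(z_m)$ of at most $9^{n+1}$ points. Choose tuples $\tau_m$ with $\nu^{\tau_m}_{p,r}(z_m)\ge1/2$. Since $\nu^{\tau_m}_{p,r}\le\nu_{p,r}$, the triangle inequality gives
$$\nu_{p,r}\le4\max_m\nu^{\tau_m}_{p,r}.\tag{6}$$
If $\nu_{p,r}=0$, any tuples satisfy (6). Condition (6) is definable, so we may choose $9^{n+1}$ tuples satisfying it as definable functions of $(p,r)$.

Let the functions $g_l$ list, for each of these tuples, all coordinates of $y_i-y_j$ and of $y_i-p$, and all the numbers $f(y_i)-f(p)$.

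Along the given map, each $y_i$ is $C^1$ outside a finite set. Put $\xi=p'$, $\lambda=(f\circ p)'$ and $\xi_i=y_i'$. By (1), almost everywhere,
$$v_i\cdot\xi_i-\lambda=(f(y_i)-f(p))'.$$
So, for each chosen tuple, (4) holds with $\rho=h=r$ and with $\Lambda$ equal to the sum in (5). Now apply (6). ∎

The integer $M$ is fixed from now on. It depends only on $n$.

**Proposition 7 (Coloring).** Fix $\sigma\in(0,1)$. For small $\varepsilon$, put
$$\eta=\varepsilon^\sigma,\qquad N=\lceil\eta^{-4M}\rceil.$$
The ball $B$ can be colored with at most $N$ colors so that, for any $p,q$ of the same color, there is $X:\mathbb R^n\to\mathbb R^n$ with
$$\operatorname{Lip}X\le\eta,\qquad|X(p)-(q-p)|\le\eta|q-p|,\tag{7}$$
and, for all $x\in B$ and $v\in D_\varepsilon(x)$,
$$\big|v\cdot X(x)-(f(q)-f(p))\big|\le\eta\big(|f(x)-f(p)|+|f(q)-f(p)|+\varepsilon\big).\tag{8}$$

*Proof. The colors.* First partition $B$ according to the integers
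$$\big\lfloor\eta^{-3}\log(|g_l(p,\varepsilon)|+\varepsilon)\big\rfloor,\qquad l=1,\dots,M.$$
This gives at most $(C\eta^{-3}\log(1/\varepsilon))^M$ classes $P$.

Let $\mathcal R=\{\varepsilon\eta^{-j}:j=0,\dots,\lceil2/\sigma\rceil\}$. For each $(\rho,h)\in\mathcal R^2$, tile $\mathbb R^n\times\mathbb R$ by a grid of half-open boxes $Q$ with sides $\rho,\dots,\rho,h$, indexed by $\mathbb Z^{n+1}$. Put
$$P_Q=\{p\in P:(p,f(p))\in Q\}.$$
Each $P_Q$ is defined by confining $|g_l(p,\varepsilon)|$, $f(p)$ and the coordinates of $p$ to intervals. So all these sets belong to one definable family, whose parameters are $\varepsilon$ and the endpoints of the intervals. In particular each has at most $C$ connected components, which we number.

The color of $p$ records its class $P$ and, for every $(\rho,h)\in\mathcal R^2$, two further data:

* the index modulo $2$ of the box $Q$ containing $(p,f(p))$;
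* the number of the component of $P_Q$ containing $p$.

Since $|\mathcal R|$ depends only on $\sigma$, there are at most $C(\eta^{-3}\log(1/\varepsilon))^M\le N$ colors.

*The vector field.* Let $p,q$ have the same color. Let $\rho$ and $h$ be the smallest elements of $\mathcal R$ exceeding $|q-p|$ and $|f(q)-f(p)|$, respectively. They exist because $\max\mathcal R\ge1/\varepsilon$.

In this grid, the box indices of the two points differ by at most one in each coordinate and agree modulo $2$. They are therefore equal. So $p$ and $q$ lie in the same component of one set $P_Q$. Join them in $P_Q$ by a path $\gamma$ from the family given by uniform connectedness. Being continuous and definable, $\gamma$ is absolutely continuous.

Along $\gamma$, each $\log(|G_l|+\varepsilon)$ stays in an interval of length $\eta^3$. Uniform monotonicity, applied to $|G_l|$, and (5) give
$$\int\nu_{\gamma(s),\varepsilon}\big(\gamma',(f\circ\gamma)'\big)\,ds\le C\eta^3.$$
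Moreover $|\gamma(s)-p|\le\sqrt n\rho$ and $|f(\gamma(s))-f(p)|\le h$. Hence (4) shows that $\nu_{p,\varepsilon,\rho,h}\le(1+\sqrt n)\nu_{\gamma(s),\varepsilon}$. The triangle inequality for integrals now yields
$$\nu_{p,\varepsilon,\rho,h}\big(q-p,f(q)-f(p)\big)\le C\eta^3.$$

Apply Lemma 5. Since $h\le\varepsilon+|f(q)-f(p)|/\eta$, the resulting field satisfies (8) with $C\eta^2$ in place of $\eta$. It also satisfies $\operatorname{Lip}X\le C\eta^3$ and $|X(p)-(q-p)|\le C\eta^3\rho$.

If $\rho>\varepsilon$, then $\eta\rho\le|q-p|$, and (7) follows. If $\rho=\varepsilon$, add a constant vector of norm at most $C\eta^3\varepsilon$ to make $X(p)=q-p$. This changes $v\cdot X$ by at most $CL\eta^3\varepsilon$, so (8) still holds. ∎

## 4. A displacement bound

**Proposition 8.** Fix $\delta\in(0,1)$. For small $\varepsilon$, every $\varepsilon$-curve on an interval $I$ satisfies
$$(\operatorname{diam}x(I))^2\le\varepsilon^{-\delta}h(I)|I|.$$

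*Proof.* Assume that $x$ is not constant, and write $h=h(I)$. Choose $\beta\in(3/2,2)$ with $4(2-\beta)<\delta/2$, and put $\alpha=1/\beta>1/2$. Since $x$ is Lipschitz, the maximum
$$S=\max_{s<t}\frac{|x(t)-x(s)|^\beta}{t-s}$$
is attained. Let $[s,s+T]$ attain it, and put $\rho=|x(s+T)-x(s)|$. We claim that
$$\mu:=hT/\rho^2\ge\varepsilon^{\delta/2}.\tag{9}$$

The claim implies the proposition. If $\rho\ge\varepsilon^4$, it gives $S\le\varepsilon^{-4(2-\beta)-\delta/2}h$. If $\rho<\varepsilon^4$, then $S=\rho^{\beta-1}(\rho/T)\le\varepsilon^2/\varepsilon\le h$. In both cases we conclude from
$$(\operatorname{diam}x(I))^2\le(\operatorname{diam}B)^{2-\beta}S|I|.$$

Suppose that (9) fails. We will construct $n+1$ almost orthogonal unit vectors in $\mathbb R^n$.

*Step 1: rescaling.* For $u\in[0,1]$, put
$$y(u)=\frac{x(s+Tu)-x(s)}\rho,\qquad z(u)=-\frac1\rho\int_s^{s+Tu}v.$$
By maximality, $y$ has modulus of continuity $u^\alpha$, and its image has diameter $1$. By (2), $y-z$ has modulus $\sqrt{\mu u}$. So $z$ has modulus $2\sqrt u$.

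Choose integers $0=b_0<b_1<\dots<b_{n+1}$ with
$$(\alpha-\tfrac12)b_j\ge b_{j-1}+3.$$
Then choose $\sigma>0$ with $4M\sigma(2+2b_n)<\delta/4$. Use the coloring of Proposition 7, give $y(u)$ the color of $x(s+Tu)$, and put $\ell_j=N^{-b_j}$.

Let $p,q$ be points of the same color on the image of $y$. Take the field $X$ of the corresponding points of $B$, and rescale it to $\hat X(w)=X(x(s)+\rho w)/\rho$. By (7) and (8),
$$\operatorname{Lip}\hat X\le1,\qquad|\hat X(p)-(q-p)|\le\eta|q-p|,\qquad|\hat X(y)\cdot z'|\le3\mu\ \text{ a.e.}$$
In particular $|\hat X|\le3$ on the image of $y$. Apply (3) to $\hat X\circ y$ and $z$, and then replace the increment of $z$ by that of $y$. For $u<u'$ this gives
$$\big|\hat X(y(u))\cdot(y(u')-y(u))\big|\le C\big((u'-u)^{\alpha+1/2}+\sqrt\mu\big).\tag{10}$$

*Step 2: nested intervals.* We construct intervals $[0,1]=I_0\supset I_1\supset\dots\supset I_{n+1}$ with
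$$|I_j|=\ell_j,\qquad\operatorname{diam}y(I_j)\ge2^{-j}\ell_j.$$
For $j\ge1$ we also construct points $p_j\in y(I_j)$ and $q_j\in y(I_{j-1})$ of the same color, with
$$d_j:=|q_j-p_j|\ge2^{-j-1}\ell_{j-1}/N.\tag{11}$$

Given $I_{j-1}$, let $d=\operatorname{diam}y(I_{j-1})$. Divide $I_{j-1}$ into intervals of length $\ell_j$. Call one of them *fast* if its image has diameter at least $2^{-j}\ell_j$.

Project $y(I_{j-1})$ onto the direction of a diameter. The projection is an interval of length $d$. The intervals that are not fast contribute a set of measure at most $2^{-j}\ell_{j-1}\le d/2$, so the fast ones contribute at least $d/2$. Among the points on the images of fast intervals, those of some one color therefore project onto a set of outer measure at least $d/(2N)$. Two of these points, $p_j$ and $q_j$, are at distance at least $d/(4N)$. Let $I_j$ be a fast interval whose image contains $p_j$.

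*Step 3: almost orthogonality.* Put $e_j=(q_j-p_j)/d_j$, and let $\hat X_j$ be the field of the pair $p_j,q_j$. For $u\in I_j$,
$$|\hat X_j(y(u))-d_je_j|\le\eta d_j+\ell_j^\alpha.$$
Let $j<k$. There are $u<u'$ in $I_{k-1}\subset I_j$ with $y(u')-y(u)=\pm d_ke_k$. By (10), (11) and $\ell_{k-1}\le\ell_j$,
$$\begin{aligned}|e_j\cdot e_k|&\le\eta+\frac{\ell_j^\alpha}{d_j}+C\,\frac{\ell_{k-1}^{\alpha+1/2}+\sqrt\mu}{d_jd_k}\\&\le\eta+CN^2\frac{\ell_j^{\alpha-1/2}}{\ell_{j-1}}+CN^2\frac{\sqrt\mu}{\ell_n^2}\\&\le\eta+\frac CN+CN^{2+2b_n}\varepsilon^{\delta/4}.\end{aligned}$$
By the choice of $\sigma$, this tends to zero with $\varepsilon$. So for small $\varepsilon$ the Gram matrix of $e_1,\dots,e_{n+1}\in\mathbb R^n$ is invertible, which is impossible. This proves (9). ∎

**Lemma 9.** Fix $\delta\in(0,1)$. For small $\varepsilon$, every $\varepsilon$-curve on $I=[s,t]$ and every Lipschitz vector field $X$ satisfy
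$$\Big|\int_IX(x)\cdot v-X(x(s))\cdot\int_Iv\Big|\le\varepsilon^{-\delta}\operatorname{Lip}(X)\,h(I)|I|.$$

*Proof.* Put $H=\varepsilon^{-\delta/2}h(I)\ge\varepsilon$. By Proposition 8 applied to subintervals, $x$ has modulus of continuity $\min\{\sqrt{Hu},\,u/\varepsilon,\,\operatorname{diam}B\}$. By (2), a primitive of $v$ has modulus $2\sqrt{Hu}$. With $u_k=2^{-k}|I|$, estimate (3) bounds the left side by
$$\operatorname{Lip}(X)\,|I|\sqrt H\,\sum_{k\ge1}\min\Big\{\sqrt H,\ \frac{\sqrt{u_k}}\varepsilon,\ \frac{\operatorname{diam}B}{\sqrt{u_k}}\Big\}.$$
The terms with $u_k<\varepsilon^3$ or $u_k>1/\varepsilon$ sum to at most $C\sqrt\varepsilon$. There are at most $C\log(1/\varepsilon)$ other terms. So the whole expression is at most $C\log(1/\varepsilon)\operatorname{Lip}(X)H|I|$, which suffices. ∎

## 5. Proof of Theorem 4

Choose $\sigma>0$ with $(12M+1)\sigma<\delta$, and use the coloring of Proposition 7. Give each time $t$ the color of $x(t)$. Put
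$$\kappa=5\sqrt\eta,\qquad E=2\varepsilon/\eta.$$
For small $\varepsilon$ we have $\kappa\le\min\{\delta,1/6\}$.

*Step 1: times of the same color.* If $s<t$ have the same color, then
$$F(t)-F(s)+\frac{|x(t)-x(s)|^2}{t-s}\le\kappa\operatorname{osc}_{[s,t]}F+E.\tag{12}$$

To prove this, put $T=t-s$, $\Delta=x(t)-x(s)$, $Z=\int_s^tv$ and $h=h([s,t])$. Let $X$ be the field of the pair $p=x(s)$, $q=x(t)$. Use Proposition 8 and Lemma 9 with exponent $\sigma/2$. Together with (2), (7) and (8), they give
$$\Big|\int_s^tX(x)\cdot v-(F(t)-F(s))T\Big|\le2\eta hT,$$
$$\Big|\int_s^tX(x)\cdot v-X(p)\cdot Z\Big|\le\sqrt\eta\,hT,$$
$$\big|X(p)\cdot Z+|\Delta|^2\big|\le\eta|\Delta|^2+2|\Delta|\sqrt{\varepsilon T}\le2\eta|\Delta|^2+\frac{\varepsilon T}\eta\le2\sqrt\eta\,hT+\frac{\varepsilon T}\eta.$$
Adding these and dividing by $T$ proves (12).

*Step 2: $F$ cannot increase much.* We show that
$$F(t)-F(s)\le H_0:=6EN^2\qquad\text{for all }s<t.\tag{13}$$

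A *climb over $[b,b+H]$* is a time interval on which $F$ starts at $b$, ends at $b+H$, and stays in $[b,b+H]$. We call $H$ its height. If $s<t$, then by continuity $[s,t]$ contains a climb over every $[b,b+H]$ with $F(s)\le b<b+H\le F(t)$.

Consider a climb of height $H>6E$. It contains a climb over the bottom third of its range, followed by a climb over the top third. These two climbs share no color, since otherwise (12) would give $H/3\le H/6+E$.

By induction on $k\ge0$, a climb of height greater than $6E\,3^{k-1}$ therefore carries at least $2^k$ colors. Choose $k$ with $2^{k-1}\le N<2^k$. Every climb then has height at most $6E\,3^{k-1}\le6EN^2$. This proves (13).

*Step 3: arbitrary times.* Fix $s<t$ and put $t_0=s$. If $t_j<t$, choose a color whose times accumulate at $t_j$ from the right. Let $t_{j+1}$ be the supremum of the times of that color in $[s,t]$. No color is used twice, so we reach $t$ in at most $N$ steps.

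By continuity, (12) holds on each $[t_j,t_{j+1}]$. By (13), the oscillation of $F$ there is at most $F(t_j)-F(t_{j+1})+2H_0$. Summing and using the Cauchy–Schwarz inequality, we get
$$\frac{|x(t)-x(s)|^2}{t-s}\le\sum_j\frac{|x(t_{j+1})-x(t_j)|^2}{t_{j+1}-t_j}\le(1+\kappa)(F(s)-F(t))+N(2H_0+E).$$
The last term is at most $C\varepsilon^{1-(12M+1)\sigma}\le\varepsilon^{1-\delta}$. Dividing by $1+\kappa$ proves the theorem. ∎

## 6. Drift near a level set

In this section we fix a level $c_*\in\mathbb R$ and a rational $\delta\in(0,1/5)$. Constants may depend on both. We first need a version of the Kurdyka–Łojasiewicz inequality for our seminorms.

**Lemma 10.** There are $c_1\in(0,1)$ and a nonincreasing integrable function $A:(0,c_1]\to[1,\infty)$, with $A(c)\le1/c$, such that the following holds. If $p\in B$ and $0<c=|f(p)-c_*|\le c_1$, then some $\xi$ satisfies
$$|\xi|\le A(c),\qquad\nu_{p,c^2}(\xi,1)\le c^{-1-\delta}.$$

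*Proof.* Take $c_*=0$, and first consider positive values of $f$. Since $f(B)$ is an interval, we may assume that it contains all small $c>0$. For $f(p)=c$, define
$$m(p)=\min\Big\{1/c,\ \inf\{|\xi|:\nu_{p,c^2}(\xi,1)\le c^{-1-\delta}\}\Big\},$$
where $\inf\emptyset=\infty$. This function is definable because $\delta$ is rational. Choose a definable curve $p(c)\in B$ with
$$f(p(c))=c,\qquad m(p(c))\ge\sup_{B\cap\{f=c\}}m-1.$$

Apply Lemma 6 with $r(c)=c^2$. For each $l$, the function $U=|G_l|+c^2$ is monotone near $0$, and $c^2\le U\le C$. The definable function $c^{1+\delta}|U'|/U$ has a limit in $[0,\infty]$ as $c\downarrow0$. This limit is zero, since otherwise $|\log U|$ would grow at least like a positive multiple of $c^{-\delta}$.

Since $|G_l'|/U\le|U'|/U+2/c$, inequality (5) gives
$$\nu_{p(c),c^2}(p'(c),1)\le c^{-1-\delta}$$
for almost all small $c$. By definability it holds for all small $c$. Hence $m\le|p'(c)|+1$ on $B\cap\{f=c\}$.

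The coordinates of $p$ are bounded and monotone near $0$, so $|p'|$ is integrable there. It is also monotone near $0$. Thus $|p'|+2$ has a nonincreasing integrable majorant $A$. Every such function satisfies $cA(c)\to0$. For small $c$ we get $m\le A(c)-1<1/c$ on $B\cap\{f=c\}$, so the required $\xi$ exists.

For negative values, take $f(p(c))=-c$ and use $-p'(c)$ in place of $p'(c)$. Finally take the larger of the two functions $A$. ∎

**Theorem 11.** There are $c_0>0$ and a continuous increasing function $\psi$ on $[c_*-c_0,c_*+c_0]$ such that the following holds for small $\varepsilon$. Let $b_-\le b_+$ lie in that interval, and let $x$ be an $\varepsilon$-curve on $I$ with
$$b_--\varepsilon^{1-\delta}\le F\le b_++\varepsilon^{1-\delta}.$$
Put
$$u=\varepsilon^{1-5\delta}|I|,\qquad R=\psi(b_+)-\psi(b_-)+\varepsilon^\delta+\sqrt u.$$
Then $\operatorname{diam}x(I)\le CR$, and every Lipschitz vector field $Y$ satisfies
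$$\Big|\int_IY(x)\cdot v\Big|\le C\big(R\sup_B|Y|+u\operatorname{Lip}Y\big).\tag{14}$$

*Proof.* Take $c_*=0$ and a small $c_0\le c_1/2$. Put
$$\psi(b)=\int_0^bA(|c|)\,dc,\qquad H=\varepsilon^{1-\delta},\qquad\theta=\varepsilon^{1-4\delta}.$$
We may assume that $H\le c_0$.

*The partition.* Let $t_0$ be the left endpoint of $I$. Let $t_i$ be the first time at which $F$ equals $F_i:=F(t_0)-iH$, as long as such a time exists. These times divide $I$ into finitely many intervals $J_i$, where $J_i$ starts at $t_i$.

By construction and Theorem 4, $|F-F_i|\le H$ on $J_i$. Writing $Z_i=\int_{J_i}v$, we obtain from Theorem 4 and (2) that
$$|Z_i|^2\le CH|J_i|.\tag{15}$$
Call $i$ *regular* if $|F_i|\ge\theta$. The other indices are consecutive. Merge their intervals into one interval $J_*$, if there are any. Then $h(J_*)\le5\theta$, so Theorem 4 and (2) give
$$\Big|\int_{J_*}v\Big|\le C\sqrt{\theta|I|}\le C\sqrt u.\tag{16}$$

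*Regular intervals.* Let $i$ be regular, and put $c=|F_i|$ and $p=x(t_i)$. Lemmas 10 and 5 give a field $X$ with $\operatorname{Lip}X\le Cc^{-1-\delta}$, $|X(p)|\le CA(c)$, and
$$|X(x)\cdot v-1|\le Cc^{-1-\delta}(H+c^2)\quad\text{on }J_i.$$
By Lemma 9,
$$\big|X(p)\cdot Z_i-|J_i|\big|\le Cc^{-1-\delta}(\varepsilon^{-\delta}H+c^2)|J_i|\le C(\varepsilon^\delta+c_0^{1-\delta})|J_i|.$$
Here we used $\theta\le c\le2c_0$ and $\theta^{-1-\delta}\varepsilon^{-\delta}H=\varepsilon^{\delta+4\delta^2}$.

For small $c_0$ and $\varepsilon$, the right side is at most $|J_i|/2$. Hence $|J_i|\le CA(c)|Z_i|$. Together with (15), this gives
$$|Z_i|\le CHA(|F_i|).$$

Associate with $F_i$ the interval of length $H$ adjacent to it on the side of $0$. These intervals have disjoint interiors, and $A(|\cdot|)\ge A(|F_i|)$ on the $i$th one. That interval lies in $[b_-,b_+]$ unless $F_i$ is within $H$ of $b_-$ or $b_+$. There are at most six such exceptions, and each has $HA(|F_i|)\le H/\theta=\varepsilon^{3\delta}$. Therefore
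$$\sum_{i\text{ regular}}|Z_i|\le C\big(\psi(b_+)-\psi(b_-)+\varepsilon^{3\delta}\big).\tag{17}$$

*Conclusion.* Apply Lemma 9 to $Y$ on $J_*$ and on each regular interval. The errors sum to at most $5\varepsilon^{-\delta}\theta|I|\operatorname{Lip}Y=5u\operatorname{Lip}Y$. The main terms are bounded by (16) and (17). This proves (14).

For the diameter, apply (14) with constant $Y$ to subintervals of $I$, and use (2). ∎

## 7. Proofs of Theorems 1 and 2

Put $t_k=\sum_{i<k}\varepsilon_i$. Let $x(t)$ be the piecewise affine curve with $x(t_k)=x_k$, and let $v(t)=v_k$ on $[t_k,t_{k+1})$. Choose a ball $B$ containing the sequence.

### Lengthy separations

For large $i$, the restriction of $x$ to $[t_i,t_j]$ is an $\varepsilon$-curve with $\varepsilon=L\max_{i\le k<j}\varepsilon_k$. Theorem 4 gives $\limsup F\le\liminf F$, so $F$ has a limit $c_*$.

Apply Theorem 11 at this level, with a rational exponent $\delta'\in(0,\delta/5)$. Take $b_-$ and $b_+$ to be the minimum and maximum of $F$ on $[t_i,t_j]$. Uniformly in $j>i$,
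$$|x_i-x_j|\le o(1)+C\sqrt{\varepsilon^{1-5\delta'}(t_j-t_i)}\qquad(i\to\infty).$$
If $|x_i-x_j|\ge r$ and $i$ is large, then $t_j-t_i\ge(r/2C)^2\varepsilon^{-1+5\delta'}$. Since $5\delta'<\delta$, this proves part 1 of Theorem 1.

### Compensation and convergence

We prove Theorem 2. Parts 2 and 3 of Theorem 1 are the case $\zeta_k=0$. Fix a rational $\delta$ with $0<\delta<\min\{a/2,1/5\}$, and put
$$I_j=[t_{2^j},t_{2^{j+1}}],\qquad r_j=2^{-j(a-\delta)}.$$
The steps in $I_j$ are at most $C2^{-ja}$, and $|I_j|\le C2^{j(1-a)}$.

*Step 1: for all large $j$, $x|_{I_j}$ is an $r_j$-curve.* By a countable union, it suffices to work on the event that the sequence stays in a fixed ball $B$ centered at $0$. Replace $\zeta_k$ by $\zeta_k1_{\{x_k\in B\}}$, which changes nothing on that event.

For $m\ge2$, Burkholder's inequality [4] bounds the $L^m$ norm of a martingale by a constant times that of its square function. With Minkowski's inequality, it gives
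$$\Big\|\sum_{i\le k<l}\varepsilon_k\zeta_k\Big\|_{L^m}\le C_m\Big(\sum_{i\le k<l}\varepsilon_k^2\Big)^{1/2}.$$
There are at most $4^j$ pairs $2^j\le i<l\le2^{j+1}$. Take $m>8/\delta$. By Markov's inequality and the Borel–Cantelli lemma, almost surely, for all large $j$ and all these pairs,
$$\Big|\sum_{i\le k<l}\varepsilon_k\zeta_k\Big|\le2^{j\delta/4}\Big(\sum_{i\le k<l}\varepsilon_k^2\Big)^{1/2}.$$

In particular $|\zeta_k|\le2^{j\delta/4}$ in this block. For large $j$, the speed of $x$ on $I_j$ is thus at most $1/r_j$, and each step has length at most $r_j$. The latter gives $v(t)\in D_{r_j}(x(t))$.

Split $[s,t]\subset I_j$ into a run of complete steps and at most two partial steps. For large $j$ we obtain
$$\Big|x(t)-x(s)+\int_s^tv\Big|^2\le C2^{j\delta/2}2^{-ja}(t-s)\le r_j(t-s).$$
This proves Step 1. The rest of the argument is deterministic.

*Step 2: estimates on each block.* Put $b_j=\sup_{t\ge t_{2^j}}F(t)$. This sequence decreases to a limit $c_*$.

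Apply Theorem 4 with exponent $\delta/2$ on successive blocks. For large $j$, $t\in I_j$ and $t'\ge t$,
$$F(t')\le F(t)+\sum_{i\ge j}r_i^{1-\delta/2}\le F(t)+r_j^{1-\delta}.$$
Thus $b_{j+1}-r_j^{1-\delta}\le F\le b_j$ on $I_j$. For large $j$, Theorem 11 therefore applies to $I_j$ and to its subintervals, with $b_-=b_{j+1}$ and $b_+=b_j$.

We have $r_j^{1-5\delta}|I_j|\le Cu_j$, where $u_j=2^{j(1-2a+6\delta)}$. Put
$$R_j=\psi(b_j)-\psi(b_{j+1})+r_j^\delta+\sqrt{u_j}+u_j.$$
Then
$$\operatorname{diam}x(I_j)\le CR_j,\qquad\max_{2^j\le K\le2^{j+1}}\Big|\sum_{2^j\le k<K}\varepsilon_k\chi(x_k)v_k\Big|\le C_\chi R_j.\tag{18}$$
For the second bound, take $Y$ in (14) to be $\chi$ times a coordinate vector. Replacing the integral by the sum costs at most $L\operatorname{Lip}(\chi)r_j|I_j|\le C_\chi u_j$.

*Step 3: summation.* The terms $\psi(b_j)-\psi(b_{j+1})$ telescope, and $\sum_jr_j^\delta<\infty$.

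If $a\le1/2$, summing (18) over the large $j\le\log_2K$ gives the bound $O(K^{1-2a+6\delta})$. Since $\delta$ is an arbitrarily small rational, part 2 follows.

If $a>1/2$, choose $6\delta<2a-1$. Then $\sum_jR_j<\infty$. By (18), both the sequence $(x_k)$ and the series $\sum_k\varepsilon_k\chi(x_k)v_k$ converge.

Let $\bar x=\lim x_k$. Taking $\chi=1$ and using $\sum\varepsilon_k=\infty$, we see that the $\varepsilon_k$-weighted averages of the $v_k$ tend to $0$. Since $D$ is locally bounded with closed graph, $\operatorname{dist}(v_k,D(\bar x))\to0$. As $D(\bar x)$ is closed and convex, $0\in D(\bar x)$. ∎

## 8. Proof of Theorem 3

Let $\mathcal E=\{(\pm1,0),(0,\pm1)\}$. For $z\in\mathbb R^2$ and $w=(w_e)_{e\in\mathcal E}\in\mathbb R^4$, put
$$f(z,w)=\sum_{e\in\mathcal E}(2+e\cdot z)|w_e|,\qquad\chi(z,w)=z_2.$$
Taking limits of gradients and convex combinations shows that $\partial^cf(z,w)$ contains
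$$\Big(\sum_e|w_e|\,e,\ \big((2+e\cdot z)s_e\big)_e\Big)$$
whenever $s_e=\operatorname{sign}w_e$ for $w_e\ne0$ and $s_e\in[-1,1]$ for $w_e=0$.

*A double step.* Suppose that $x_k=(z,0)$ with $z\in[-1,1]^2$, and choose $e\in\mathcal E$. At step $k$ take $s_e=-\varepsilon_{k+1}/\varepsilon_k$, and at step $k+1$ take $s_e=1$. Take all other coefficients to be zero.

The first step leaves $z$ unchanged and produces $w_e=\varepsilon_{k+1}(2+e\cdot z)>0$. The second gives
$$x_{k+2}=\big(z-\varepsilon_{k+1}^2(2+e\cdot z)e,\ 0\big).$$
So we can move $z$ in any chosen coordinate direction, by a distance between $\varepsilon_{k+1}^2$ and $3\varepsilon_{k+1}^2$.

*The sequence.* Stay at $z=(-\frac12,-\frac12)$, $w=0$, using the zero subgradient, until $\varepsilon_k\le1/3$. Then repeat the following lap of four sides, using double steps:

1. increase $z_1$ until $z_1\ge\frac12$;
2. increase $z_2$ until $z_2\ge\frac12$;
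3. decrease $z_1$ until $z_1\le-\frac12$;
4. decrease $z_2$ until $z_2\le-\frac12$.

Each overshoot is at most $1/3$. Hence $z$ stays in $[-1,1]^2$, and each side has length between $1$ and $5/3$. The sum of $\varepsilon_{k+1}^2$ over the double steps of one side is therefore at most $5/3$.

Since the steps are nonincreasing and $\sum\varepsilon_k^2=\infty$, every side is completed. Moreover, at least $c\sum_{k<K}\varepsilon_k^2-C$ laps are completed before step $K$, for some $c>0$. In particular, the sequence is bounded and does not converge.

*Compensation.* The first coordinate of $\varepsilon_k\chi(x_k)v_k$ is $-z_2$ times the increment of $z_1$. It is always nonnegative, and its sum over a lap is at least $1$. This gives the stated lower bound.

*Separations.* Let $\varepsilon_k=k^{-a}$ with $0<a\le1/2$, and let a side start at index $i$ and end at index $j$. Then $|x_i-x_j|\ge1$ and
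$$\sum_{i\le k<j}\frac1k\le\sum_{i\le k<j}\varepsilon_k^2\le C.$$
Hence $j\le Ci$, and
$$\sum_{i\le k<j}\varepsilon_k\le\frac1{\varepsilon_j}\sum_{i\le k<j}\varepsilon_k^2\le\frac C{\varepsilon_i}.\qquad∎$$
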